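\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\def\C{\mathbb C}\def\R{\mathbb R}\def\Z{\mathbb Z}\def\P{\mathbb P}\def\E{\mathbb E}
\def\U{\mathcal U}\def\J{\mathcal J}\def\H{\mathcal H}
\def\dist{\operatorname{dist}}\def\gw{\mathbin{\dot\wedge}}\def\eps{\varepsilon}

\title[Exponential mixing for every birational map of a rational surface]{Exponential mixing and limit theorems for every birational map of a rational surface}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
De Th\'elin and Vigny proved exponential mixing of all orders and the CLT for birational maps of $\P^k$ whose indeterminacy orbits satisfy an energy condition. We show that no condition is needed in dimension two. Every birational map of a rational surface with dynamical degree $\lambda>1$ is exponentially mixing of all orders for a measure of maximal entropy, and H\"older observables satisfy the almost sure invariance principle. When the energy condition fails, the near collisions of the indeterminacy orbits are the source of the estimates.
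\end{abstract}

\maketitle

\noindent\textbf{Mathematics Subject Classification (2020): 37F80, 37A25, 37A50, 32H50}

\section{Introduction}

A chaotic map $f$ should turn an observable $\varphi$ into a sequence $\varphi\circ f^n$ that behaves like a sequence of independent random variables. To justify this, one finds a canonical invariant measure, shows that its correlations decay exponentially, and derives the limit theorems of probability. For birational maps, the indeterminacy points obstruct all three steps.

Let $f$ be a birational map of a smooth complex projective surface, with dynamical degree $\lambda>1$. Its entropy is at most $\log\lambda$ \cite{DS}. Let $I^+$ and $I^-$ be the indeterminacy sets of $f$ and $f^{-1}$. Diller and Favre \cite{DF} showed that, on a suitable model, the orbit of $I^-$ never meets $I^+$, and they constructed Green currents $T^\pm$. Finer results have relied on a quantitative form of this separation, the energy condition
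\begin{equation}\tag{E}\label{E}
\sum_{n\ge0}\lambda^{-n}\,\big|\log\dist(f^n(I^-),I^+)\big|<\infty .
\end{equation}
Under \eqref{E}, the measure $T^+\wedge T^-$ is mixing \cite{BD} and has maximal entropy \cite{Du}. The condition holds, on a suitable model, for maps defined over number fields \cite{JR}. It fails for some complex maps \cite{Fa}, whose Green currents can even be carried by pluripolar sets \cite{Bu}. Our first result dispenses with it.

\begin{theorem}[Exponential mixing of all orders]\label{main}
Let $f$ be a birational map of a smooth complex projective rational surface $X_0$, with $\lambda>1$. There are an invariant probability measure $\mu$ of entropy $\log\lambda$, giving no mass to curves, and $\kappa\in(0,1)$ with the following property. For $0<\alpha\le1$ there is $C_\alpha$ such that
\[
\Big|\Big\langle\mu,\prod_{j=1}^r\varphi_j\circ f^{n_j}\Big\rangle-\Big\langle\mu,\prod_{j\le i}\varphi_j\circ f^{n_j}\Big\rangle\Big\langle\mu,\prod_{j>i}\varphi_j\circ f^{n_j}\Big\rangle\Big|\le C_\alpha\, r\,\kappa^{\alpha(n_{i+1}-n_i)}
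\]
for all $1\le i<r$, all $n_1<\dots<n_r$, and all $\varphi_j:X_0\to\C$ with $|\varphi_j|\le1$ and $\alpha$-H\"older constant at most $1$. In particular,
\[
\Big|\Big\langle\mu,\prod_{j=1}^r\varphi_j\circ f^{n_j}\Big\rangle-\prod_{j=1}^r\langle\mu,\varphi_j\rangle\Big|\le C_\alpha\, r^2\,\kappa^{\alpha\min_j(n_{j+1}-n_j)}.
\]
\end{theorem}

For H\'enon maps, exponential mixing is due to Dinh \cite{Di}, and to Bianchi and Dinh \cite{BiD1} for all orders. For birational maps of $\P^k$ satisfying the analogue of \eqref{E}, it is due to Vigny \cite{Vi}, and to De Th\'elin and Vigny \cite{DV} for all orders. On a non-rational projective surface, $f$ is conjugate to an automorphism \cite{DF}, a case treated in \cite{BiD2}. Theorem~\ref{main} therefore completes the picture for projective surfaces.

To our knowledge, no rate of mixing and no central limit theorem was known for any map violating \eqref{E}. The symbolic approach of Luo and Zhou \cite{LZ} gives uniqueness and the Bernoulli property, for measures that integrate the logarithm of the distance to the singular set. Our $\mu$ is Dujardin's geometric intersection of $T^+$ and $T^-$ \cite{Du}, and we check along the way his hypothesis that this intersection is not zero. We obtain nothing in dimension $k\ge3$, and our $\kappa$ is not explicit.

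The papers \cite{BiD1,BiD2,DV} deduce the CLT from the work of Bj\"orklund and Gorodnik \cite{BG}. Since our bound is linear in $r$, we can use a theorem of Gou\"ezel \cite{Go} instead and obtain more.

\begin{theorem}[CLT and invariance principle]\label{clt}
Let $\varphi:X_0\to\R$ be H\"older with $\langle\mu,\varphi\rangle=0$. Put $S_n=\sum_{j<n}\varphi\circ f^j$ and $\sigma^2=\sum_{n\in\Z}\langle\mu,\varphi\cdot\varphi\circ f^n\rangle$. Then $S_n/\sqrt n\to\mathcal N(0,\sigma^2)$ in law. Moreover, for every $\eps>0$, the process $(S_n)$ can be coupled with a Brownian motion $W$ of variance $\sigma^2$ so that $S_n=W_n+o(n^{1/4+\eps})$ almost surely.
\end{theorem}

The proofs in \cite{Vi,DV} integrate a potential of the diagonal against the derivatives of the observables, following an idea of \cite{Di}. Ours ends in the same way, in \S\ref{s5}. For this to work, the places where an observable varies along a curve must not come extremely close to $I^+$ at later times. Under \eqref{E}, this is an energy estimate.

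When \eqref{E} fails, some orbit of $I^-$ passes extremely close to $I^+$, and each such passage blows a tiny piece of curve up to a near copy of a fixed algebraic curve. In \S\ref{s3} we use this to build discs with two special points: the orbit of the first stays away from $I^+$, and the Green potential is $-\infty$ at the second. A difference of Green functions with these two poles keeps a positive mass forever, and the main error in its evolution has a favourable sign. In \S\ref{s4} we show that an almost closed curve contains many such discs. We subtract them repeatedly, and what remains has exponentially small area. This scheme is modelled on the growth lemmas of hyperbolic dynamics \cite{Yo,CD}. The use of Ahlfors' theory to find discs in iterated curves goes back to \cite{BLS}.

\section{Background on birational maps of surfaces}

We write $a\lesssim b$ for $a\le Cb$, with $C$ independent of the curves, times and observables, and $a\asymp b$ for $a\lesssim b\lesssim a$. The constant $\kappa\in(0,1)$ may increase from one statement to the next. We normalize $dd^c\log|z|=\delta_0$, write $|dw|^2=dw\wedge d^cw$ on Riemann surfaces, and let $\Delta_r=\{|z|<r\}$.

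By \cite{DF} and \cite[\S4]{BD}, we may conjugate $f$ to a map of a smooth projective rational surface $X$ with the following properties.
\begin{enumerate}
\item[(i)] The countable sets $I^+_\infty=\bigcup_{n\ge1}I(f^n)$ and $I^-_\infty=\bigcup_{n\ge1}I(f^{-n})$ are disjoint. Thus $q\in I^-$ has a forward orbit $q_j=f^j(q)$, and $p\in I^+$ has a backward orbit $p_{-j}=f^{-j}(p)$.
\item[(ii)] On $H^{1,1}(X,\R)$, $\lambda$ is a simple eigenvalue of $f^*$ and the other eigenvalues have modulus at most $1$. There are nef classes with $f^*\theta^+=\lambda\theta^+$, $f_*\theta^-=\lambda\theta^-$ and $\theta^+\cdot\theta^-=1$.
\item[(iii)] $\theta^+\cdot f(p)>0$ for $p\in I^+$ and $\theta^-\cdot f^{-1}(q)>0$ for $q\in I^-$. Here $f(p)$ is the curve into which $p$ is blown up.
\end{enumerate}
Every statement below has a counterpart for $f^{-1}$.

Let $\omega$ be the Fubini--Study form of a projective embedding. We identify $H^{1,1}(X,\R)$ with a space $\H\ni\omega$ of smooth closed forms, and put $\ell=1+\log^+(1/\dist(\cdot,I^+))$. For a smooth closed form $\alpha$, write $f^*\alpha=\alpha_1+dd^cv_\alpha$ with $\alpha_1\in\H$ and $v_\alpha$ linear in $\alpha$. Then $v_\alpha$ is smooth outside $I^+$ and $|v_\alpha|\lesssim\|\alpha\|\ell$. If $\alpha$ is nef, then $v_\alpha\lesssim\|\alpha\|$ \cite[\S2]{BD}. By (iii) and the negativity lemma, $v_{\theta^+}$ has a pole along every exceptional curve over $I^+$ in a resolution of $f$. So we can normalize the potentials so that $-v_{\theta^+}\asymp\ell$.

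Iterating, with $\alpha_0=\alpha$, we get
\begin{equation}\label{pot}
\begin{gathered}
f^{j*}\alpha=\alpha_j+dd^cU^\alpha_j,\qquad U_j^\alpha=\sum_{i<j}v_{\alpha_{j-1-i}}\circ f^i,\\
\alpha_j=\lambda^j(\alpha\cdot\theta^-)\theta^++O(\lambda^{j/4}).
\end{gathered}
\end{equation}
Hence $|U_j^\alpha|\lesssim\sum_{i<j}\lambda^{j-i}\ell\circ f^i$, and $U^\alpha_j\lesssim\lambda^j$ if $\alpha$ is nef. The functions $u_j=\lambda^{-j}U_j^{\theta^+}\le0$ decrease with $j$. The currents $\lambda^{-j}f^{j*}\alpha$ converge to $(\alpha\cdot\theta^-)T^+$, and the Lelong numbers of $T^\pm$ vanish outside $I^\pm_\infty$ \cite[\S2]{BD}.

Let $\Lambda_j$ be the largest of the numbers $1$, $|\log\dist(q_j,p)|$ and $|\log\dist(p_{-j},q)|$, for $p\in I^+$ and $q\in I^-$. We say that $f$ has \emph{finite energy} if $\sum\lambda^{-j}\Lambda_j<\infty$. This implies \eqref{E}.

A current is \emph{uniformly laminar} if it is locally an average of disjoint graphs. For two such currents, $S^+\gw S^-$ is the average of the isolated intersection points of the graphs.

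\begin{theorem}[{\cite[Theorems 1, 2 and \S4.1]{Du}, \cite{BD}}]\label{duj}
There is a finite measure $T^+\gw T^-$ which dominates $S^+\gw S^-$ for all uniformly laminar $S^\pm\le T^\pm$, and is a countable sum of such products. If it is not zero, its normalization $\mu$ is invariant, mixing, and has entropy $\log\lambda$. Under \eqref{E} it is not zero, and $\mu$ is the limit of the normalized measures $f^m_*\beta\wedge f^{n*}\beta'$ for any K\"ahler forms $\beta,\beta'$.
\end{theorem}

Since $T^\pm$ give no mass to curves, neither does $\mu$.

Next, let $z$ be coordinates centred at a point $p$, let $\psi_0=\log|z|$, and let $\psi_1=\log\|\tilde F\|$, where $\tilde F$ is holomorphic with an isolated zero at $p$. If a rational map $F:X\dashrightarrow X$ is indeterminate at $p$, then $F^*\omega=dd^c\psi_1$ near $p$ for such a $\psi_1$. For a positive closed current $S$, let $\nu_i(\tau)$ be the mass of $S\wedge dd^c\psi_i$ on $\{\psi_i<-\tau\}$. Recall that $\nu_0(\tau)\asymp r^{-2}\|S\|_{B(p,r)}\lesssim\|S\|$ for $r=e^{-\tau}$, and that $\nu_0(\tau)$ decreases to the Lelong number $\nu(S,p)$.

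\begin{lemma}\label{lelong}
There are $K_0\ge3$ and $\tau_0$ such that $\nu_i(K_0\tau)\le K_0\nu_j(\tau)$ for $\tau\ge\tau_0$ and $i,j\in\{0,1\}$. If $S=\alpha+dd^cU$ with $\alpha$ smooth and $U\le0$, then
\[
\int_{\psi_i<-\tau_0}|\psi_i|\,S\wedge dd^c\psi_i\lesssim\|\alpha\|_\infty+|U(p)|.
\]
\end{lemma}

\begin{proof}
This is Demailly's comparison argument \cite[Ch.~III]{De}. Near $p$ we have $|\psi_i|\le k|\psi_j|$ for some $k\geq1$. The function $\max(\psi_j,\psi_i/2k-2\tau)$ equals $\psi_j$ near $\{\psi_j=-\tau\}$ and equals $\psi_i/2k-2\tau$ on $\{\psi_i<-5k\tau\}$. Stokes' formula gives the first claim with $K_0=5k$. This reduces the second claim to a bound on $\int_{\tau_0}^\infty\nu_0(\tau)d\tau$, which is the Lelong--Jensen formula.
\end{proof}

We also need Ahlfors' theory \cite{Ah}, \cite[Ch.~XIII]{Ne}. An \emph{island} of a meromorphic function $\phi$ over a disc $Q$ is a relatively compact component of $\phi^{-1}(Q)$. It is \emph{simple} if $\phi$ is injective on it.

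\begin{theorem}[Ahlfors]\label{ahl}
\emph{(a)} A non-constant meromorphic function on $\C$ has a simple island over one of any five Jordan domains with disjoint closures.

\emph{(b)} Let $Q_1,\dots,Q_N\subset\P^1$, $N\ge5$, be discs with disjoint closures. There is a constant $c$ with the following property. Let $\phi$ be meromorphic on the closure of a planar domain $W$ bounded by $b$ piecewise analytic curves. Let $S$ be the area of $\phi(W)$ counted with multiplicity, the sphere having area $1$, and let $L$ be the length of $\phi(\partial W)$. Then the numbers $s_i$ of simple islands over $Q_i$ satisfy
\[
\sum_i(S-s_i)\le4S+2(b-1)+cL .
\]
\end{theorem}

Part (b) combines the lower bound $(N-2)S-(b-1)-O(L)$ on the total number of islands with the upper bound $S+O(L)$ on the sum of their degrees over each $Q_i$.

Finally, $X$ dominates $\P^2$ or a Hirzebruch surface. So it has a base point free linear system $|H|$, with $H^2>0$, whose general member is a smooth rational curve. A \emph{random curve} is a member chosen with a smooth probability density compactly supported among the smooth members. We parametrize it by $\gamma:\P^1\to X$ with uniformly bounded derivative. Almost surely $\gamma$ avoids $I^\pm_\infty$, and $\omega_0=\E[\gamma]$ is a smooth closed form. For any holomorphic curve $\gamma$ avoiding $I^+_\infty$, we write $\gamma_n=f^n\circ\gamma$. This curve avoids $I_\infty^+$ too.

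\section{A family of test discs}\label{s3}

In this section $f$ has infinite energy. We first isolate collisions much closer than all the previous ones.

\begin{lemma}\label{record}
There are $p\in I^+$ and $q\in I^-$ with infinite orbits, and an infinite set $\J$ of integers, such that $u_j(q)\to-\infty$ and, as $J\to\infty$ in $\J$, with $\Lambda=\Lambda_J$:
\begin{itemize}
\item $\Lambda\ge\lambda^{J/2}$ and $\dist(q_J,p)=e^{-(1+o(1))\Lambda}$;
\item $f^J$ and $f^{-J}$ are holomorphic and $e^{o(\Lambda)}$-Lipschitz on balls of radius $e^{-o(\Lambda)}$ centred at $q$ and $p$ respectively.
\end{itemize}
The same $p,q,\J$ satisfy the symmetric statements for $f^{-1}$.
\end{lemma}

\begin{proof}
Put $\Lambda_J^*=\sum_{i<J}\Lambda_i$. The derivative of $f$ is bounded by a negative power of the distance to $I^+$. So $f^J$ is holomorphic and $e^{C\Lambda^*_J}$-Lipschitz on $B(q,e^{-C\Lambda^*_J})$ for each $q\in I^-$, and likewise for $f^{-J}$ at each $p\in I^+$.

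Call $J$ a \emph{$K$-record} if $\Lambda_J\ge K\Lambda^*_J$. If $K$ is large and $\Lambda_J$ is attained by $(p,q)$, then $\dist(q_J,p)$ and $\dist(p_{-J},q)$ are both $e^{-\Lambda_J+O(\Lambda_J^*)}$. It is enough to show that, for every $K$, the sum of $\lambda^{-J}\Lambda_J$ over the $K$-records diverges. Indeed, one pair $(p,q)$ then accounts for a divergent subseries for every $K$. This gives $u_j(q)\to-\infty$ and its counterpart at $p$, and we choose $\J$ among the records of this pair, with $K\to\infty$ and $\Lambda_J\ge\lambda^{J/2}$.

Suppose that $p$ has a finite orbit. Then $\dist(p_{-j},q)\ge c$, and $\dist(q_j,p)\ge c^{j+1}$ because $f^{-1}$ is Lipschitz near that orbit. The case where $q$ has a finite orbit is symmetric. Such pairs contribute $O(1+j)$ to $\Lambda_j$, so the pair selected above has infinite orbits.

Now take a pair with infinite orbits, and an integer $l$. There is $c_l>0$ such that $\dist(q_j,p)<c_l$ cannot hold for two indices $j<j'\le j+l$. Otherwise $q_j=f^{j-j'}(q_{j'})$ would be close both to $p$ and to $p_{j-j'}\ne p$. The same holds for $\dist(p_{-j},q)$. Hence $\Lambda_j\le C_l(1+j)$ outside a set $\mathcal D$ that meets each interval of length $l$ in at most $2|I^+||I^-|$ points. Therefore
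\[
\Lambda^*_{j+1}\le(1+K\mathbf 1_{\mathcal D}(j))\Lambda_j^*+C_l(1+j)+\Lambda_j\mathbf 1_{\{K\text{-records}\}}(j).
\]
For $l$ large, the product of $n$ consecutive factors $1+K\mathbf 1_{\mathcal D}$ is $O(\lambda^{n/2})$. Thus
$\sum\lambda^{-j}\Lambda^*_j\lesssim1+\sum_{K\text{-records}}\lambda^{-J}\Lambda_J$, and the left side is infinite.
\end{proof}

Consider the curves $Z^-=f^s(p)$ and $Z^+=f^{-s}(q)$, whose components are rational.

\begin{lemma}\label{curves}
For $s$ large, $Z^\mp\cap I^\pm_\infty=\varnothing$. Moreover, for any components $C\subset Z^-$ and $C'\subset Z^+$, there are infinitely many pairs $(x,x')\in C\times C'$, with distinct $x$ and distinct $x'$, such that some $f^t$ is a local biholomorphism sending $x$ to $x'$. No iterate of $f$ contracts $C$.
\end{lemma}

\begin{proof}
If $p'\in I^+$ and $p'_{-j}\in Z^-$, then $p'_{-j-s}=p$. As $p$ has an infinite orbit, this happens for finitely many $s$ only. For the same reason, the curves $f^s(p)$ for different $s$ have no common component.

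By (iii) and the push-pull formula, $\lambda^2(\theta^+)^2=(f^*\theta^+)^2>(\theta^+)^2$. So $(\theta^+)^2>0$, and only finitely many irreducible curves are orthogonal to $\theta^+$. For $s$ large, we thus have $\theta^+\cdot C>0$, and symmetrically $\theta^-\cdot C'>0$.

Since $C$ avoids $I_\infty^+$, its image under $f^t$ has class $f^t_*\{C\}$. It is a curve, and it meets $C'$ for all large $t$, say at $x'=f^t(x)$. The map $f^t$ is holomorphic at $x$ and $f^{-t}$ is holomorphic at $x'$. Finally $f^{t+s}(x)=q$ and $f^{-t-s}(x')=p$, so each of $x,x'$ determines $t$.
\end{proof}

Fix such an $s$. Passing to a subsequence of $\J$, we assume that $y_i=\lim_{J\in\J}p_{-J-i}$ exists for every $i\ge0$, and symmetrically for $f^{-1}$. If $y_i\in Z^-\setminus I(f^{-s})$, then $y_{i+s}=p$, so $y_{i'}\in I^+_\infty$ for all $i'\ge i+s$. Hence only finitely many points of $Z^-$ are of the form $y_i$.

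Call a smooth point $x$ of $Z^-$ \emph{marked} if it is not one of the $y_i$ and some forward iterate of $x$ lies on $Z^+$. By Lemma~\ref{curves}, each component of $Z^-$ has infinitely many marked points.

A \emph{disc} is a holomorphic map defined near $\overline\Delta_2$. A \emph{model disc} is a disc embedded in the smooth part of $Z^-$. We let $\U(g,\eps)$ be the set of discs at uniform distance less than $\eps$ from $g$. On each component of $Z^-$, fix five disjoint model discs with marked centres, and let $\U_\eps$ be the union of their neighbourhoods $\U(g,\eps)$.

\begin{proposition}\label{return}
Let $g$ be a model disc whose centre $x$ is marked, with $f^t(x)=q$. There is $\eps(g)>0$ such that, for every $\eps>0$, there are $n\ge1$ and a compact set $\mathcal K\subset X\setminus I^+$ with the following property. For every $g'\in\U(g,\eps(g))$:
\begin{enumerate}
\item[(a)] there is $z_2\in\Delta_{1/4}$ with $f^t(g'(z_2))=q$;
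\item[(b)] there is an embedded disc $\phi$ in $\Delta_{1/4}$ such that $f^n\circ g'\circ\phi\in\U_\eps$, and $f^i\circ g'\circ\phi$ takes its values in $\mathcal K$ for $0\le i<n$.
\end{enumerate}
\end{proposition}

\begin{proof}
Choose a compact neighbourhood $V$ of $x$ that misses $I(f^t)$ and the points $p_{-J-t}$ for large $J\in\J$. The disc $f^{t-s}\circ g$ meets $Z^+$ at an isolated point, and $f^s$ contracts $Z^+$ to $q$. By Rouch\'e's theorem and the three circles theorem, there are $r_0<1/8$ and $\eps(g),c,k>0$ such that each $g'\in\U(g,\eps(g))$ maps $\Delta_{2r_0}$ into $V$ and has a point $z_2\in\Delta_{r_0}$ with
\[
f^t(g'(z_2))=q,\qquad \max_{|z-z_2|\le r}\dist(f^t(g'(z)),q)\ge cr^k\quad(r\le r_0).
\]

Fix a small $\eta>0$. For each $J\in\J$ take any such $g'$, and put
\[
w_J(z)=f^{J+t}\big(g'(z_2+e^{-\eta\Lambda}z)\big),\qquad |z|<2 .
\]
By Lemma~\ref{record}, $w_J$ is holomorphic and tends uniformly to $p$. It omits $p$, by the choice of $V$. Moreover
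\[
\dist(w_J(0),p)=e^{-(1+o(1))\Lambda},\qquad\sup_{\Delta_1}\dist(w_J,p)\ge e^{-(k\eta+o(1))\Lambda}.
\]
Write $f^{s*}\omega=dd^c\psi_1$ near $p$. Suppose that the derivative of $f^s\circ w_J$ is bounded on $\Delta_{3/2}$ along a subsequence. Then $\psi_1\circ w_J$ is a negative harmonic function up to $O(1)$. Harnack's inequality gives $\Lambda\lesssim k\eta\Lambda$, which is false for $\eta$ small.

So by Zalcman's lemma \cite{Za}, rescalings of $f^s\circ w_J$ subconverge to a non-constant entire curve. It lies in a component of $Z^-$. By Theorem~\ref{ahl}(a), it has a simple island over a neighbourhood of one of the five model discs. Hence, along a subsequence, $f^s\circ w_J$ restricts to a disc of $\U_\eps$.

As the $g'$ were arbitrary, one $J$ works for all $g'$. Put $n=t+J+s$. The orbits considered start in the compact set $\{y\in V:\dist(f^t(y),q)\le Ce^{-\eta\Lambda}\}$, which misses $I(f^n)$. This gives $\mathcal K$.
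\end{proof}

Fix a small $\eps_0>0$, less than $\eps(g)$ for each of the chosen model discs. A \emph{test disc} is a disc $g\in\U_{\eps_0}$ avoiding $I_\infty^+$. Applying (b) repeatedly gives nested discs. Their intersection contains a point $z_1\in\overline\Delta_{1/4}$ such that the whole orbit of $g(z_1)$ stays in a fixed compact subset of $X\setminus I^+$.

Let $G_r(z,\cdot)$ be the Green function of $\Delta_r$, extended by zero, and let $\eta_{r,z}$ be the harmonic measure. We have $U_j^\omega\lesssim\lambda^j$ everywhere and $|U_j^\omega(g(z_1))|\lesssim\lambda^j$. Jensen's formula and \eqref{pot} give
\begin{equation}\label{jensen}
\int G_r(z_1,\cdot)\,g_j^*\omega\lesssim\lambda^j\quad(\tfrac12\le r\le\tfrac32),\qquad\text{hence}\qquad\int_{\Delta_1}g_j^*\omega\lesssim\lambda^j .
\end{equation}
Also, $g_j$ is $Ce^{Cj}$-Lipschitz on the disc of centre $z_1$ and radius $C^{-1}e^{-Cj}$. Using Cauchy--Schwarz outside that disc, we get
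\begin{equation}\label{length}
\int|dG_r(z_1,\cdot)|\,|g_j'|\lesssim((1+j)\lambda^j)^{1/2}\qquad(\tfrac12\le r\le1).
\end{equation}

\begin{definition}
A \emph{cut-off} assigns to each test disc $g$ a function $h=h^+-h^-$ and a positive measure $\sigma_g\ge dd^ch$. We require that $0\le h^+\le1$ and $h^-\ge0$, that the non-empty sets $\{h^\pm>\tau\}$, $\tau>0$, be round discs in $\Delta_1$, and that, uniformly in $g$:
\begin{enumerate}
\item[(C1)] $\int\ell\circ g_j\,d\sigma_g+\int(|dh^+|+|dh^-|)|g_j'|\lesssim(\kappa\lambda)^j$;
\item[(C2)] $\int h^-g_j^*\omega\lesssim\lambda^j$;
\item[(C3)] $\int h\,g_j^*\theta^+\ge\delta_0\lambda^j$ for $j\ge j_0$, where $\delta_0>0$.
\end{enumerate}
\end{definition}

\begin{lemma}\label{green}
For $R$ large, $h^+=R^{-1}\min(G_{1/2}(z_2,\cdot),R)$ and $h^-=9R^{-1}G_{1/2}(z_1,\cdot)$ define a cut-off, with $\sigma_g=9R^{-1}\delta_{z_1}$.
\end{lemma}

\begin{proof}
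We have
\[
R\,dd^ch=(\eta_{1/2,z_2}-9\eta_{1/2,z_1})-\eta'+9\delta_{z_1},
\]
where $\eta'$ is a probability measure on the circle $\{G_{1/2}(z_2,\cdot)=R\}$. The first term is negative by Harnack's inequality, so $dd^ch\le\sigma_g$. Conditions (C1) and (C2) follow from \eqref{jensen} and \eqref{length}.

Since $u_j\le0$ and $u_j(g(z_1))$ is bounded, \eqref{pot} gives
\[
R\,\lambda^{-j}\int h\,g_j^*\theta^+\ge-C+\int|u_j\circ g|\,d\eta',
\]
with $C$ independent of $R$. Now $u_{j+t}\le\lambda^{-t}u_j\circ f^t$, each $u_j$ is continuous at $q$, and $u_j(q)\to-\infty$. As $R\to\infty$, the image of the circle under $f^t\circ g$ shrinks to $q$, uniformly in $g$. So the last integral exceeds $C+1$ for $R$ and $j$ large.
\end{proof}

\section{Preliminary estimates}\label{s4}

The goal of this section is Proposition~\ref{approx}. Until its statement, $f$ has infinite energy.

\begin{definition}
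A \emph{weighted curve} consists of the following data.
\begin{itemize}
\item A holomorphic map $\gamma:\Sigma\to X\setminus I_\infty^+$, where $\Sigma=\P^1$ or $\Delta_2$.
\item A positive measure $P$ on the set of domains $W\Subset\Sigma$ bounded by a finite number $b(W)\ge0$ of analytic curves. The \emph{weight} $\chi=\int\mathbf 1_W\,dP$ is required to be integrable with compact support.
\item A finite positive measure $\sigma$ with $dd^c\chi\ge-\sigma$.
\end{itemize}
\end{definition}

We attach to it an area, a mass, a flux and a boundary term:
\begin{gather*}
A_n=\lambda^{-n}\!\int\chi\,\gamma_n^*\omega,\qquad M_n=\lambda^{-n}\!\int\chi\,\gamma_n^*\theta^+,\qquad F_n=\lambda^{-n}\!\int\ell\circ\gamma_n\,|dd^c\chi|,\\
B_n=\lambda^{-n}\!\int(b(W)-1)^+dP+\sum_{i\ge n}\lambda^{-i}\Big(\int\ell\circ\gamma_i\,d\sigma+\int\operatorname{length}\gamma_i(\partial W)\,dP\Big).
\end{gather*}
For a set $\U$ of discs, let $D_n(\U)$ be $\lambda^{-n}$ times the $P$-integral of the largest number of disjoint embedded discs $\phi$ in $W$ with $\gamma_n\circ\phi\in\U$. Replacing $(\gamma,\chi)$ by $(\gamma_n,\lambda^{-n}\chi)$ shifts the origin of time by $n$.

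We have $M_{n+1}-M_n=\lambda^{-n-1}\int v_{\theta^+}\circ\gamma_n\,dd^c\chi$ and $-v_{\theta^+}\asymp\ell$. Hence, for some $c>0$,
\begin{equation}\label{mono}
c\lambda^{-n}\!\int\ell\circ\gamma_n\,(dd^c\chi+\sigma)\le M_n-M_{n+1}+C\lambda^{-n}\!\int\ell\circ\gamma_n\,d\sigma ,
\end{equation}
and, by summation,
\begin{equation}\label{sum}
c\sum_{n\le i<n'}F_i\le M_n-M_{n'}+CB_n .
\end{equation}
Using \eqref{pot} in the same way, with the negative function $U_j^\omega-C\lambda^j$, we get
\begin{equation}\label{area}
A_{n+j}\le c_0M_n+C\lambda^{-j/2}A_n+CB_n,\qquad c_0=\omega\cdot\theta^-.
\end{equation}

The next proposition says that almost closed curves which lose no mass contain many discs close to $Z^-$.

\begin{proposition}\label{islands}
Take a sequence of weighted curves, indexed by $k$, such that $A_0$ is bounded, $\liminf M_0>0$, $B_0\to0$, and $F_n\to0$ for each $n$. There is a component $C$ of $Z^-$ such that all but finitely many $x\in C$ are centres of model discs $g$ with the following property: for every $\eps>0$ there is $n$ with $\limsup_kD_n(\U(g,\eps))>0$.
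\end{proposition}

All quantities in the proof are linear in $P$, so the statement also holds when $\gamma$ is random.

\begin{proof}
\textbf{Step 1: a Lelong number at $q$.} By \eqref{pot}, the currents $R_n=\lambda^{-n}(\gamma_n)_*\chi$ have bounded mass for each $n$. Their boundaries tend to $0$. After extraction, they converge to positive closed currents $S_n$.

Let $\pi_1,\pi_2:\Gamma\to X$ be the minimal resolution of $f$. Outside the exceptional curves of $\pi_1$, any smooth closed $(1,1)$-form $\beta$ on $\Gamma$ is $\pi_1^*\alpha+dd^cw$, where $\alpha$ is in the class $\pi_{1*}\{\beta\}$ and $|w|\lesssim\ell\circ\pi_1$. Since $F_n\to0$, the integral of $\beta$ on the lift of $R_n$ tends to $\{S_n\}\cdot\pi_{1*}\{\beta\}$.

Forms $\beta$ pulled back by $\pi_2$ give $\{S_{n+1}\}=\lambda^{-1}f_*\{S_n\}$. So $\{S_n\}$ tends to a positive multiple of $\theta^-$, and $\|S_n\|$ is bounded.

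Next let $z$ be coordinates centred at $q$, and let $\xi$ be a bump function equal to $1$ near $q$. The form $dd^c(\xi\log|z|)$ lifts by $\pi_2$ to a smooth form $\beta$, and $\pi_{1*}\{\beta\}=-\{Z\}$ for an effective divisor $Z$ with support $f^{-1}(q)$. The form is positive near $q$. By Stokes, its integral against $S_{n+1}$ outside a small ball tends to $-\nu(S_{n+1},q)$ as the ball shrinks. Hence $\lambda\,\nu(S_{n+1},q)\ge\{S_n\}\cdot Z$. By (iii), $\nu(S_{n_0},q)>0$ for some $n_0$.

\textbf{Step 2: choice of a scale at $p$.} Take $J\in\J$ large, and put $n=n_0+J$ and $S=S_n$. As $f^J$ is a local biholomorphism at $q$, we have $\nu(S,q_J)\gtrsim\lambda^{-J}\ge\Lambda^{-2}$.

Use the notation of Lemma~\ref{lelong} at $p$, with $f^{s*}\omega=dd^c\psi_1$. Then $\nu_0\lesssim1$ and $\nu_0(\Lambda/2)\gtrsim\Lambda^{-2}$. The interval $[\sqrt\Lambda,\Lambda/2]$ contains $\gtrsim\log\Lambda$ disjoint intervals $[\tau/K_0^2,K_0^2\tau]$. On one of them, $\nu_0$ is comparable to a constant $\nu>0$, with ratios bounded independently of $J$. By Lemma~\ref{lelong}, $\nu_1\asymp\nu$ on $[\tau/K_0,K_0\tau]$. Also $\{\psi_1<-\tau\}\subset B(p,r/3)$, where $r=e^{-\tau/K_0^2}$.

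\textbf{Step 3: the part of the curves near $p$.} For $\tau'\in[\tau,2\tau]$, put $W'=W\cap\{\psi_1\circ\gamma_n<-\tau'\}$. In this step, every quantity attached to $W'$ is integrated against $\lambda^{-n}P$, and $k$ is large in terms of $J$.

\emph{Area.} If $\xi$ is a bump function equal to $1$ near $p$, then $\xi\,dd^c\psi_1-dd^c(\xi\psi_1)$ is smooth and $|\xi\psi_1|\lesssim\ell$. Since $F_n\to0$, we get $\langle R_n,\xi\,dd^c\psi_1\rangle\to\int\xi\,S\wedge dd^c\psi_1$. So $\gamma_{n+s}(W')$ has area $\asymp\nu$.

\emph{Length.} On the shell $\{\tau\le-\psi_1\le2\tau\}$, the measure $d\psi_1\wedge d^c\psi_1\wedge S$ has mass $\int_\tau^{2\tau}\nu_1\lesssim\tau\nu$. By the coarea formula and Cauchy--Schwarz, and since $B_0\to0$, we can choose a generic $\tau'$ such that $\gamma_{n+s}(\partial W')$ has length $\lesssim\nu/\sqrt\tau$.

\emph{Topology.} The sum of $b-1$ over the components of $W'$ is at most $(b(W)-1)^+$ plus the number of components of $\P^1\setminus W'$ contained in $W$. By the maximum principle, the image under $\gamma_n$ of such a component leaves $B(p,r)$, while its boundary lies in $B(p,r/3)$. By Lelong's inequality, it has area $\gtrsim r^2$ in $B(p,r)$. So the sum is $\lesssim\nu_0(\tau/K_0^2)+o(1)\lesssim\nu$.

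\textbf{Step 4: islands.} Fix a rational function $\pi$ on $X$, holomorphic near $Z^-$ as a map to $\P^1$ and non-constant on each component. Suppose that the conclusion fails. On each component choose $N$ points without the stated property, lying over distinct regular values of $\pi|_{Z^-}$. Take small disjoint discs $Q_i$ around these values. The inverse branches through the chosen points, on slightly smaller discs, are model discs $g_i$. For suitable $\eps_i>0$, we have $D_j(\U(g_i,\eps_i))\to0$ for every $j$.

Let $J\to\infty$, with $k=k(J)$ so large that Step 3 applies and all the $D_{n+s}(\U(g_i,\eps_i))$ are $o(\nu)$. The currents $\nu^{-1}\lambda^{-n}\int(\gamma_{n+s})_*[W']\,dP$ have mass $\asymp1$. Their boundaries tend to $0$ and their supports tend to $Z^-$. A limit is therefore $\sum c_C[C]$, and some component $C$ has $c_C\gtrsim1$.

Apply Theorem~\ref{ahl}(b) to $\pi\circ\gamma_{n+s}$ on the components of $W'$, with the discs $Q_i$ attached to $C$, and integrate against $\nu^{-1}\lambda^{-n}P$. By Step 3, the right side is bounded in the limit, independently of $N$. The mean covering number tends to $\sum c_{C'}\deg\pi|_{C'}$.

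A simple island over $Q_i$ is close to one branch of $Z^-$. Those close to the branch of $g_i$ give discs of $\U(g_i,\eps_i)$, so they are negligible. By comparison of areas, the others number at most $\sum c_{C'}\deg\pi|_{C'}-c_C$ in the limit. Hence $Nc_C\lesssim1$, which is absurd for $N$ large.
\end{proof}

\begin{corollary}\label{mine}
For every $K$ there are $\delta>0$ and $n_1$ with the following property. If a weighted curve satisfies $A_0\le KY$, $M_0\le Y$ and $B_0\le\delta Y$, then either $M_{n_1}\le(1-\delta)Y$, or $D_n(\U_{\eps_0})\ge\delta Y$ for some $n\le n_1$.
\end{corollary}

\begin{proof}
Otherwise take counterexamples with $Y=1$, $\delta=1/k$ and $n_1=k$. By \eqref{sum}, $M_0\to1$ and $F_n\to0$ for each $n$. Proposition~\ref{islands} gives a model disc $g$ with a marked centre, and a time $n$, such that $\limsup D_n(\U(g,\eps(g)))>0$. By Proposition~\ref{return}, $\limsup D_{n'}(\U_{\eps_0})>0$ for some $n'$, a contradiction.
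\end{proof}

We now subtract cut-offs repeatedly. If $\gamma_t\circ\phi$ is a test disc, we write $h_\phi$ and $\sigma_\phi$ for its function and its measure, transported to $\Sigma$ by $\phi$. All conditions on the discs $\phi$ are open. So they can be chosen in a fixed countable family, measurably in $(\gamma,W)$.

\begin{proposition}\label{growth}
Fix a cut-off. There is $T\ge1$ with the following property. Take a weighted curve with $A_0\lesssim1$ and $B_n\lesssim\kappa^n$. Then there are times $t_j\in[jT,(j+1)T)$ and measures $P_j$ on embedded discs $\phi$ in $\Sigma$, of mass $\lesssim\lambda^{t_j}$, such that the $\gamma_{t_j}\circ\phi$ are test discs and
\[
\chi^k=\chi-\sum_{j<k}\int h_\phi\,dP_j,\qquad\sigma^k=\sigma+\sum_{j<k}\int\sigma_\phi\,dP_j
\]
come from weighted curves. Moreover $\int\mathbf 1_{\phi(\Delta_2)}dP_k\le\chi^k$ and, with a larger $\kappa<1$, the weight $\chi^k$ satisfies $A_n\lesssim\kappa^{kT}$ and $B_n\lesssim\kappa^n$ for $n\ge kT$.
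\end{proposition}

\begin{proof}
Suppose that disjoint discs $\phi$ have been selected in the domains $W$ at time $t_k$, and let $P_k$ be their distribution. Remove from each $W$ the closures of the sets $\phi(\{h^+>\tau\})$, with $\tau$ uniform in $(0,1)$. Then add the sets $\phi(\{h^->\tau\})$ as new domains, with $\tau>0$ distributed according to Lebesgue measure. The new weight is $\chi^k-\int h_\phi\,dP_k$. By (C1) and the coarea formula, the boundary term of $\chi^k$ is at most
\[
\bar B_n=C\kappa^n+C\sum_{j<k}\lambda^{-t_j}\|P_j\|\,\kappa^{n-t_j}\qquad(n\ge kT).
\]

Put $K=c_0+2$, and take $\delta,n_1$ from Corollary~\ref{mine}. We will choose, in this order, small constants $\delta_1\le\delta$, $\delta_2\le\delta$, $\delta_3$, and a large $T$. With $Y_k=(1-\delta_3)^kY_0$, we prove by induction that $\chi^k$ satisfies
\[
M_{kT}\le Y_k,\qquad A_{kT}\le KY_k,\qquad\bar B_{kT}\le\delta_2Y_k .
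\]
This holds for $k=0$ if $Y_0$ is a large constant.

Apply Corollary~\ref{mine} at time $kT$. In the first alternative, take $P_k=0$. By \eqref{sum}, $M_{(k+1)T}\le(1-\delta+C\delta_2)Y_k$. In the second alternative, select test discs at a time $t_k\le kT+n_1$. Doing so for only a fraction of the measure on domains, we arrange that $\|P_k\|=\delta_1Y_k\lambda^{t_k}$. If $T\ge n_1+j_0$, then \eqref{sum} and (C3) give $M_{(k+1)T}\le(1+C\delta_2-\delta_0\delta_1)Y_k$ for the new weight.

In both cases, \eqref{area} and (C2) give
\begin{align*}
A_{(k+1)T}&\le(c_0+CK\lambda^{-T/2}+C\delta_2+C\delta_1)Y_k,\\
\bar B_{(k+1)T}&\le(\delta_2+C\delta_1)\kappa^{T-n_1}Y_k .
\end{align*}
The induction closes if $C\delta_1\le1/3$, $C\delta_2\le\frac13\min(\delta,\delta_0\delta_1)$, $\delta_3\le\frac12\min(\delta,\delta_0\delta_1,1/K)$, and $T$ is large. The bounds for $n\ge kT$ follow from \eqref{area} and the formula for $\bar B_n$.
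\end{proof}

\begin{corollary}\label{smooth}
Every test disc satisfies $\int_{1/2<|z|<1}\ell\circ g_n\,d\mathrm{Leb}\lesssim(\kappa\lambda)^n$. Consequently, a fixed smooth radial non-increasing function $h=h^+$, equal to $1$ on $\Delta_{1/2}$ and compactly supported in $\Delta_1$, is a cut-off. For $\sigma_g$ one can take a multiple of the Lebesgue measure of the annulus.
\end{corollary}

\begin{proof}
For $1/2\le r\le1$, the weight $\chi=G_r(z_1,\cdot)$ on $g$ is the integral of the indicator functions of its superlevel discs. With $\sigma=\delta_{z_1}$, it satisfies the hypotheses of Proposition~\ref{growth}, by \eqref{jensen} and \eqref{length}. Use the cut-off of Lemma~\ref{green}. Then $dd^c\chi^k+\sigma^k\ge\eta_{r,z_1}$. For $kT\le n<(k+1)T$, inequality \eqref{mono} gives
\[
\lambda^{-n}\int\ell\circ g_n\,d\eta_{r,z_1}\lesssim A_n+A_{n+1}+B_n\lesssim\kappa^n .
\]
Integration in $r$ proves the first claim. Together with \eqref{jensen}, it gives (C1) for $h$. Condition (C2) is empty.

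For (C3), let $h_1=h_1^+-h_1^-$ be the cut-off of Lemma~\ref{green}. The weights $h_1^-$ and $h$ both have $B_n\lesssim\kappa^n$. Letting $j\to\infty$ in \eqref{area} gives $M_n(h_1^-)\ge-C\kappa^n$. So for $n$ large,
\[
A_n(h)\ge A_n(h_1^+)\gtrsim M_n(h_1^+)\ge\delta_0/2 .
\]
The same limit in \eqref{area}, now for $h$, gives $M_n(h)\gtrsim1$ for $n$ large.
\end{proof}

We now drop the assumption on the energy. Fix a smooth projective surface $X'$ with a birational morphism to $X$, which is an isomorphism outside a finite set $\mathcal S\subset X$. Curves are lifted to $X'$ without change of notation.

\begin{proposition}\label{approx}
Let $\gamma$ be a random curve and let $\Phi=\prod_{i=1}^r\varphi_i\circ\gamma_{j_i}$, where the $j_i\in[t,m]$ are distinct, $t\ge1$, $|\varphi_i|\le1$ and $\|\varphi_i\|_{C^2(X')}\le K$, $K\ge1$. There is a $C^2$ function $a$ on $\P^1$, depending measurably on $\gamma$, with $|a|\le1$, such that for all $n\ge m+2t$,
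\begin{align}
\lambda^{-n}\,\E\int|\Phi-a|\,\gamma_n^*\omega&\lesssim rK\kappa^t,\label{a1}\\
\lambda^{-n}\,\E\int\ell\circ\gamma_n\,d\rho&\lesssim K^2\kappa^{n-m-2t},\qquad\text{where }\rho=|dd^ca|+|da|^2.\label{a2}
\end{align}
\end{proposition}

\begin{proof}[Proof in the case of infinite energy]
Choose the cut-off $h$ of Corollary~\ref{smooth} to be the square of a smooth function, so that $|dh|^2/h$ is bounded. Apply Proposition~\ref{growth} to $W=\P^1$, starting at time $m+t$, for $k=\lfloor t/T\rfloor$ steps. In the original time, we get
\[
1=\chi^k+\sum_{j<k}\int h_\phi\,dP_j,
\]
with distinct times $t_j\in[m+t,m+2t]$, $\|P_j\|\lesssim\lambda^{t_j}$ and $0\le\chi^j\le1$. Put
\[
a=\sum_{j<k}\int\Phi(\phi(0))\,h_\phi\,dP_j .
\]
Then $|a|\le1$. By Cauchy--Schwarz, $|da|^2\le\sum\int|dh_\phi|^2h_\phi^{-1}dP_j$. So $\rho\lesssim\sigma^k$, and \eqref{a2} is the bound on $B_n$.

The weight $\chi^k$ contributes $O(\kappa^t)$ to \eqref{a1}. By \eqref{jensen}, a disc $\phi$ contributes $O(\lambda^{-t_j})$ times the oscillation of $\Phi$ on $\phi(\Delta_1)$. The square of the diameter of $\gamma_i\circ\phi(\Delta_1)$ in $X'$ is $\lesssim$ the area of $\gamma_i\circ\phi(\Delta_2)$, as in \cite{BrD}. The $P_j$-integral of this area is at most the area of $\gamma_i$ in $X'$, which is $\lesssim\lambda^i$. By Cauchy--Schwarz, the total contribution of the discs is
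\[
\lesssim K\sum_{j<k}\sum_{i\le m}\lambda^{(i-t_j)/2}\lesssim K\lambda^{-t/2}.
\]
Finally, $a$ is a countable sum. We keep a finite part of it, which changes \eqref{a1} arbitrarily little by \eqref{jensen}, and makes $a$ smooth.
\end{proof}

\begin{proof}[Proof in the case of finite energy]
We use energy estimates in the spirit of \cite{BD,Vi}. By \eqref{pot} for $f^{-1}$, the currents $\lambda^{-n}f^n_*\omega_0$ have negative potentials that are bounded on $I^+$, uniformly in $n$. Lemma~\ref{lelong} gives $\E\int\ell\circ\gamma_n\,\gamma_n^*(\omega+f^*\omega)\lesssim\lambda^n$. Integrating by parts on $\P^1$, we obtain
\[
\E\int|d(v_\alpha\circ\gamma_n)|^2\lesssim\|\alpha\|^2\lambda^n\qquad(\alpha\in\H).
\]
For a random function $\xi$ on $\P^1$, put $\|\xi\|=(\E\int|d\xi|^2)^{1/2}+\E\int|\xi|\,d\mathrm{Leb}$. Let $j\le n$. By \eqref{pot}, the measure $\lambda^{-j}\gamma_j^*\omega-c_0\lambda^{-n}\gamma_n^*\theta^+$ is the sum of a density $O(\lambda^{-3j/4})$ and of $dd^cw$, where
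\[
\Big(\E\int|dw|^2\Big)^{1/2}\lesssim\sum_{i<j}\lambda^{-j}\lambda^{(j-i)/4}\lambda^{i/2}+\sum_{i\ge j}\lambda^{-i/2}\lesssim\lambda^{-j/2}.
\]
Therefore
\begin{equation}\label{sob}
\Big|\E\int\xi\,\big(\lambda^{-j}\gamma_j^*\omega-c_0\lambda^{-n}\gamma_n^*\theta^+\big)\Big|\lesssim\lambda^{-j/2}\|\xi\| .
\end{equation}
Take $\xi=-v_{\theta^+}\circ\gamma_n\asymp\ell\circ\gamma_n$. We have
\[
\int\xi\,\gamma^*\theta^+=\lambda^{-n}\int\xi\,\gamma_n^*\theta^++\int d\xi\wedge d^c(u_n\circ\gamma),
\]
whose expectation is $\lesssim\lambda^{n/2}$. Since $H\cdot\theta^+>0$, Poincar\'e's inequality gives $\|\xi\|\lesssim\lambda^{n/2}$. Hence, by \eqref{sob},
\begin{equation}\label{fe}
\E\int\ell\circ\gamma_n\;\gamma_j^*\omega\lesssim\lambda^{(n+j)/2}\qquad(j\le n).
\end{equation}
If $X'=X$, we can now take $a=\Phi$. In general we truncate near $\mathcal S$.

Outside $\mathcal S$, write a K\"ahler form of $X'$ as $\omega'=C_0\omega+dd^c\psi$, with $\psi\le0$ and $\psi\asymp\log\dist(\cdot,\mathcal S)$ near $\mathcal S$. Let $R=\lambda^t$. Let $\vartheta$ be a fixed smooth function of $\psi/R$, with values in $[0,1]$, equal to $1$ on $\{\psi\ge-R\}$ and to $0$ on $\{\psi\le-2R\}$. Put $a=\prod(\vartheta\varphi_i)\circ\gamma_{j_i}$.

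Let $G$ be smooth and convex on $(-\infty,0]$, constant on $(-\infty,-3]$, with $G'\le1$ and $G''>0$ on $(-3,0]$. Then $\psi_R=R\,G(\psi/R)$ is smooth on $X$ and is $O(R)$. The closed form $\omega_R=C_0\omega+dd^c\psi_R$ is positive, and $\omega_R\gtrsim\omega'+R^{-1}d\psi\wedge d^c\psi$ on $\{\psi\ge-2R\}$. By Cauchy--Schwarz,
\[
\rho\lesssim K^2\sum_{j\le m}(1+m-j)^2\gamma_j^*\omega_R .
\]
Integration by parts gives $\int|d(\psi_R\circ\gamma_j)|^2\lesssim R\lambda^j$. So \eqref{fe} holds for $\omega_R$ with an extra factor $R^{1/2}$, and \eqref{a2} follows.

For \eqref{a1}, take $\xi=(1-\vartheta)\circ\gamma_j$ with $t\le j\le m$. Then $\|\xi\|\lesssim1+(\lambda^j/R)^{1/2}$. Also $\lambda^{-j}\int\xi\,\gamma_j^*\omega\lesssim e^{-cR}$, since $1-\vartheta$ is supported within distance $Ce^{-cR}$ of $\mathcal S$. Applying \eqref{sob} at the times $j$ and $n$ gives $\lambda^{-n}\E\int\xi\,\gamma_n^*\omega\lesssim\lambda^{-t/2}$. It remains to sum over the $r$ factors.
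\end{proof}

\section{Exponential mixing of all orders and limit theorems}\label{s5}

Let $\gamma,\gamma'$ be independent random curves, and put $\gamma'_n=f^{-n}\circ\gamma'$. Almost surely there are exactly $d_{m+n}$ orbits $(x_i)_{i\in\Z}$ with $x_{-m}$ on $\gamma$ and $x_n$ on $\gamma'$, where
\[
d_n=f^{n*}H\cdot H=\lambda^n(H\cdot\theta^+)(H\cdot\theta^-)(1+O(\kappa^n)).
\]
They correspond to the intersection points of $\gamma_j$ and $\gamma'_{j'}$, for any $j,j'\ge0$ with $j+j'=m+n$. Let $\hat\mu_{m,n}$ be the expectation of the uniform measure on these orbits. It is a probability measure on $X^\Z$.

\begin{proposition}\label{decor}
Let $\Phi$ and $\Psi$ be products of at most $r$ factors $\varphi_i(x_i)$ with distinct indices, where $|\varphi_i|\le1$ and $\|\varphi_i\|_{C^2(X')}\le K$, $K\ge1$. Suppose that the indices in $\Phi$ lie in $[t-m,0]$. Then
\[
|\hat\mu_{m,n}(\Phi)-\hat\mu_{m,n'}(\Phi)|\lesssim rK^2\kappa^t\qquad(n,n'\ge4t).
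\]
If moreover the indices in $\Psi$ lie in $[8t,n-t]$, then
\[
|\hat\mu_{m,n}(\Phi\Psi)-\hat\mu_{m,n}(\Phi)\hat\mu_{m,n}(\Psi)|\lesssim rK^2\kappa^t .
\]
\end{proposition}

\begin{proof}
View $\Phi$ as a function on the curve $\gamma$, and let $a,\rho$ be given by Proposition~\ref{approx}. Put $j_1=m+3t$ and $I=\lambda^{-j_1}\E\int a\,\gamma_{j_1}^*\theta^+$. Apply \eqref{pot} between the times $j_1$ and $j\ge m+4t$, integrate by parts, and use \eqref{a2}. For each smooth closed form $\alpha$, we get
\begin{equation}\label{class}
\lambda^{-j}\,\E\int a\,\gamma_j^*\alpha=(\alpha\cdot\theta^-)I+O(K^2\kappa^t).
\end{equation}
Now $\hat\mu_{m,n}(\Phi)=d_{m+n}^{-1}\E\int\Phi\,\gamma_{m+n}^*\omega_0$. So \eqref{a1} and \eqref{class} give
\[
\hat\mu_{m,n}(\Phi)=I/(H\cdot\theta^+)+O(rK^2\kappa^t)\qquad(n\ge4t).
\]
This proves the first claim.

Define $a',\rho',I'$ in the same way from $\Psi$, $\gamma'$ and $f^{-1}$. Put $j=m+4t$ and $j'=n-4t$. By \eqref{a1}, up to an error $O(rK\kappa^t)$,
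\[
\hat\mu_{m,n}(\Phi\Psi)=d_{m+n}^{-1}\,\E\sum_{\gamma_j(z)=\gamma'_{j'}(z')}a(z)a'(z').
\]

Let $(\alpha_i)$ and $(\alpha_i^*)$ be dual bases of $\H$. By \cite{BGS}, the diagonal of $X\times X$ is $\Omega+dd^cV$. Here $\Omega$ is $\sum\alpha_i\otimes\alpha_i^*$ plus terms vanishing on products of curves, and $V$ is smooth off the diagonal, with
\[
\pm V\le\mathbf V:=C(1+|\log\dist(x,y)|)\,\hat\omega ,
\]
where $\hat\omega$ is a K\"ahler form on the blow-up of the diagonal. We pull this identity back by $\gamma_j\times\gamma'_{j'}$, which is almost surely transverse to the diagonal, and test it on $a\otimes a'$.

By independence and \eqref{class}, the term $\Omega$ contributes
\[
d_{m+n}^{-1}\lambda^{m+n}\big(II'\,\theta^+\!\cdot\theta^-+O(K^2\kappa^t)\big)=\hat\mu_{m,n}(\Phi)\hat\mu_{m,n}(\Psi)+O(rK^2\kappa^t).
\]

For the other term, Cauchy--Schwarz shows that the real and imaginary parts of $\pm dd^c(a\otimes a')$ are $\lesssim\rho(z)+\rho'(z')$. By symmetry, it suffices to bound $\lambda^{-m-n}\E\int\mathbf V\wedge\rho$. Fix $\gamma$ and $x=\gamma_j(z)$, and average over $\gamma'$. In coordinates $w$ centred at $x$, the restriction of $\hat\omega$ to $\{x\}\times X$ is $\lesssim\omega+dd^c\log|w|$. By Lemma~\ref{lelong} and \eqref{pot},
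\[
\int_X\mathbf V(x,\cdot)\wedge f^{j'*}\omega_0\lesssim\sum_{i<j'}\lambda^{j'-i}\ell(f^i(x)).
\]
Thus, by \eqref{a2},
\[
\lambda^{-m-n}\,\E\int\mathbf V\wedge\rho\lesssim\sum_{i\ge0}\lambda^{-j-i}\,\E\int\ell\circ\gamma_{j+i}\,d\rho\lesssim K^2\kappa^{2t}.\qedhere
\]
\end{proof}

Take $X'=X$. The first estimate and its counterpart for $f^{-1}$ show that $\hat\mu_{m,n}$ converges, as $m,n\to\infty$, to a probability measure $\hat\mu$ on $X^\Z$. The shift sends $\hat\mu_{m,n}$ to $\hat\mu_{m+1,n-1}$, so $\hat\mu$ is invariant. By the second estimate it is mixing. It is carried by sequences whose consecutive terms lie on the graph of $f$. Such a sequence is the orbit of $x_0$ whenever $x_0\notin I^+_\infty\cup I^-_\infty$.

\begin{proposition}\label{ident}
The measure $T^+\gw T^-$ is not zero, and $\hat\mu$ is the law of the orbit of a point distributed according to its normalization $\mu$.
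\end{proposition}

\begin{proof}
The law of $x_0$ under $\hat\mu_{m,n}$ is $d_{m+n}^{-1}f^m_*\omega_0\wedge f^{n*}\omega_0$, and $\omega_0$ is a difference of K\"ahler forms. So in the case of finite energy the result is contained in Theorem~\ref{duj}.

Assume that the energy is infinite. Apply Proposition~\ref{islands} to the random closed curves $\gamma_k$ with weight $\lambda^{-k}$, and symmetrically to $\gamma_k'$. We get components $C\subset Z^-$ and $C'\subset Z^+$. Choose a pair $(x,x')$ as in Lemma~\ref{curves} avoiding the finitely many exceptional points. After applying $f^t$ near $x$, we obtain small discs in $f^t(C)$ and in $C'$ that meet only at $x'$. Along suitable sequences of $m$ and $n$, the curves $\gamma_m$ and $\gamma'_n$ contain on average $\gtrsim\lambda^m$ and $\gtrsim\lambda^n$ disjoint parameter discs whose images are close to these two. We take them so close that any two of opposite kinds have an isolated intersection point.

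If $\gamma_m(z)\in I(f^{-m})\setminus I(f^{-j})$, then $\gamma_i(z)\in I^-$ for some $i\le m-j$. There are $O(\lambda^{m-j})$ such points $z$. Fix $j$ large and discard the discs containing one of them. This leaves $\gtrsim\lambda^m$ discs on average.

Two independent copies of $\gamma_m$ meet outside $I(f^{-m})$ in at most $H^2$ points. So two distinct discs in the support of a limit distribution cannot meet outside $I(f^{-j})$: otherwise $\gtrsim\lambda^{2m}$ pairs of approximating discs would meet there on average. The limit current $S^-\lesssim T^-$ is therefore uniformly laminar outside a finite set. We construct $S^+\lesssim T^+$ in the same way.

The measure $S^+\gw S^-$ is not zero. It has no atom, since $T^+$ and $T^-$ never both have a positive Lelong number at the same point. Let $\mu'\ne0$ be its restriction to a small open set where both currents are uniformly laminar. By Theorem~\ref{duj}, $T^+\gw T^-\ne0$ and $\mu'\lesssim\mu$.

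Isolated intersection points persist under perturbation, so $\mu'$ is also dominated by a multiple of the law of $x_0$ under $\hat\mu$. Thus $\hat\mu$ and the law of the orbit of a $\mu$-random point are ergodic and not mutually singular. Hence they are equal.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
The measure $\mu$ has entropy $\log\lambda$ and gives no mass to curves, so it can be viewed on any birational model. Let $X'$ dominate both $X$ and $X_0$. Continuous functions on $X'$ are $\mu$-almost everywhere continuous on $X$. So we can let $m,n\to\infty$ in Proposition~\ref{decor}, and its second estimate holds for $\mu$.

Put $t=\lfloor(n_{i+1}-n_i)/8\rfloor$; we may assume that $t\ge1$. Regularize the $\varphi_j$ on $X'$ at scale $\eps$. Each changes by $O(\eps^\alpha)$, remains bounded by $1$, and has $C^2$ norm $O(\eps^{-2})$. The difference to be estimated is thus $\lesssim r\eps^\alpha+r\eps^{-4}\kappa^t$. Taking $\eps=\kappa^{t/8}$ and increasing $\kappa$ gives the first inequality. The second follows by splitting off the factors one at a time.
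\end{proof}

\begin{proof}[Proof of Theorem~\ref{clt}]
We use \cite[Theorem~1.2]{Go}. It states that a centred stationary process $(\xi_n)$ in $L^p$, $p>2$, satisfies the CLT and the almost sure invariance principle with any error exponent larger than $p/(4p-4)$, under the following condition. Take two groups of consecutive blocks of times, separated by a gap $k$, with $N$ blocks in total, each of length at most $L$. Let $(t_n)$ be constant on each block, with $|t_n|\le\eps_1$. Then the expectation of $\exp(i\sum t_n\xi_n)$ must differ from the product of the expectations over the two groups by at most $C(1+L)^{CN}e^{-ck}$.

Take $\xi_n=\varphi\circ f^n$. For $\eps_1$ small, the functions $e^{it_n\varphi}$ satisfy the hypotheses of Theorem~\ref{main}. So the difference is at most $C_\alpha NL\kappa^{\alpha k}$, and the condition holds. As $\varphi$ is bounded, $p$ is arbitrary. The correlations are summable by Theorem~\ref{main}, so the limiting variance is $\sigma^2$.
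\end{proof}

\end{document}
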